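\documentclass[reqno,10pt,a4paper,oneside]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lema}[teo]{Lemma}
\newtheorem{coro}[teo]{Corollary}
\newtheorem{conj}[teo]{Conjecture}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{ej}[teo]{Example}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}

\title{The inverse sieve problem at positive density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Walsh proved that a set $S\subseteq[N]^d$ with more than $N^{k-1+\varepsilon}$ elements and $O(p^k)$ residue classes modulo each prime is essentially algebraic, provided $k<d$. We treat the endpoint $k=d$, where $S$ occupies at most $\alpha p^d$ classes with $\alpha<1$. Apart from $O(N^{d-2/3+\varepsilon})$ points, such a set is covered by preimages of ill-distributed sets of integers under boundedly many linear forms. For $\alpha\le1/4$ the exponent improves to the optimal $d-1+\varepsilon$. For every $\alpha<1$ we reach the exponent $d-1+\varepsilon$ with linear varieties of codimension $O(1/\varepsilon)$ in place of hyperplanes.
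\end{abstract}

\maketitle

\section{Introduction}

A sieve turns the information that a set of integer points misses many residue classes into a bound for its size. The large sets known to behave in this way have an algebraic origin, the squares being the standard example. Croot and Elsholtz \cite{CL} and Helfgott and Venkatesh \cite{HV} suggested that there are no others, and this is known as the inverse sieve problem. Write $[N]=\{0,\dots,N\}$. The main result in several dimensions is the following theorem of Walsh \cite{W}, whose case $d=2$ is in \cite{HV}.

\begin{teo}[Walsh]\label{walsh}
Fix integers $0\le k<d$ and reals $\alpha,\varepsilon,\eta>0$. If $S\subseteq[N]^d$ meets fewer than $\alpha p^k$ classes modulo each prime $p$, then either $|S|\ll N^{k-1+\varepsilon}$, or a nonzero integer polynomial of degree $O(1)$ and height $N^{O(1)}$ vanishes on all but $\eta|S|$ points of $S$.
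\end{teo}

Walsh later removed the size condition at the price of a polylogarithmic degree \cite{W2}, and Menconi, Paredes and Sasyk \cite{MPS} carried Theorem \ref{walsh} over to varieties over global fields. These results need $k<d$. They leave out the usual setting of the large sieve, in which $S$ occupies at most $\alpha p^d$ classes for a fixed $\alpha<1$. There one knows that $|S|\ll N^{d-1/2+\varepsilon}$ \cite{Hux}, while the threshold suggested by Theorem \ref{walsh} is $N^{d-1+\varepsilon}$. For $d=1$, describing the sets in between is the inverse conjecture for the large sieve, studied in \cite{CMPY,GH,Han,Shao}. For $d\ge2$ we know of no earlier structure theorem.

In this paper we extend Theorem \ref{walsh} to $k=d\ge2$. The conclusion has to change, since the points whose first coordinate is a square satisfy no equation of bounded degree. What takes the place of an equation is linear structure.

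Let $[S]_p$ denote the reduction of $S$ modulo $p$, and write
$$\E_{p\le R}\,a_p=\Big(\sum_{p\le R}\frac{\log p}{p}\Big)^{-1}\sum_{p\le R}a_p\frac{\log p}{p}.$$
A \emph{flat} is a set $L=x+U$, where $x\in\Z^d$ and $U$ consists of the integer points of a subspace spanned by integer vectors of length at most $N$. Given $R$, put
$$\rho_p(L)=\frac{|[L]_p\cap[S]_p|}{|[L]_p|},\qquad \rho(L)=\E_{p\le R}\,\rho_p(L).$$
We say that $L$ is \emph{$\eta$-saturated} by $S$ if $\rho(L)\ge1-\eta$. Thus $S$ occupies nearly every class of $L$ modulo nearly every prime up to $R$. Finally, set
$$\theta(\alpha)=\begin{cases}0&\text{if }0<\alpha\le1/4,\\ 2\sqrt\alpha-1&\text{if }1/4\le\alpha\le4/9,\\ 1/3&\text{if }4/9\le\alpha<1.\end{cases}$$

\begin{teo}\label{hyper}
Let $d\ge2$ and $\alpha,\varepsilon,\eta\in(0,1)$. Let $\gamma>0$ be sufficiently small in terms of $d$ and $\varepsilon$, and put $R=N^\gamma$. There is a constant $C=C(d,\alpha,\varepsilon,\eta,\gamma)$ with the following property. If $S\subseteq[N]^d$ occupies at most $\alpha p^d$ classes modulo every prime $p$, then there are at most $C$ primitive linear forms $\ell_i$ such that all but $CN^{d-1+\theta(\alpha)+\varepsilon}$ points of $S$ lie on $\eta$-saturated hyperplanes of the form $\{\ell_i=a\}$.
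\end{teo}

So either $S$ is small, or it is essentially one-dimensional. To see this, let $A_i$ be the set of integers $a$ for which $\{\ell_i=a\}$ is saturated. At most $\alpha p/(1-\sqrt\eta)$ classes $a$ satisfy $\rho_p(\{\ell_i=a\})\ge1-\sqrt\eta$, and each element of $A_i$ lies in these classes outside a set of primes of relative weight at most $\sqrt\eta$. Hence the $A_i$ are ill-distributed sets of integers, with essentially the same $\alpha$, and the sets $\ell_i^{-1}(A_i)$ cover $S$ up to the stated error.

If flats of larger codimension are allowed, we obtain the threshold of Theorem \ref{walsh} for every $\alpha<1$, with a codimension that does not depend on $d$.

\begin{teo}\label{flats}
Under the hypotheses of Theorem \ref{hyper}, all but $CN^{d-1+\varepsilon}$ points of $S$ lie on $\eta$-saturated flats of codimension at most $168/\varepsilon$.
\end{teo}

The exponent $d-1$ cannot be lowered, either here or in the case $\alpha\le1/4$ of Theorem \ref{hyper} (see \S\ref{examples}). We expect Theorem \ref{hyper} to hold with $\theta=0$ for every $\alpha<1$, but we do not prove this. Theorem \ref{flats} has content only when $d>168/\varepsilon$, and it does not bound the number of directions of the flats.

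The proof of Theorem \ref{walsh} compares $O(r^k)$ vanishing conditions with about $r^d$ monomials, and has no counterpart when $k=d$. Our main tool is instead a large sieve with moduli up to $N^{n/(n+1)}$, rather than $N^{1/2}$. This level is familiar from the polynomial sieve for thin sets in $n$ variables \cite{BPW}, where it comes from bounds for exponential sums over varieties. No such bounds are available for arbitrary sets $[S]_p$. We take the moduli to be products of many small primes and regard each new prime as a step of a random walk on lattices. The method of Eskin and Margulis \cite{EM} then shows that the resulting fractions are well spaced on average, unless the Fourier transforms of the $[S]_p$ concentrate on a rational subspace. For $\alpha<4/9$ we also use the determinant method, as in \cite{HV,Sal}. The count of lines that follows it is analogous to the one in Vermeulen's work on affine dimension growth \cite{Ver}.

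In \S\ref{low} we state the sieve estimate, Proposition \ref{key}, and collect some one-dimensional lemmas. Theorems \ref{hyper} and \ref{flats} are deduced from it in \S\ref{sechyper} and \S\ref{secflats}, and it is proved in \S\ref{seckey}. Examples are given in \S\ref{examples}, and \S\ref{further} contains an application and a conjecture.

\section{Sieving beyond the square root}\label{low}

\subsection{Notation}
We assume throughout that $N$ is large, and we abbreviate $\E_{p\le R}$ to $\E_p$. Implied constants, and the small constant $c>0$, may depend on all the fixed parameters. We write $A\lesssim B$ if $A\ll R^{C}B$ with an exponent $C$ depending \emph{only} on $d$ and on the integer $n$ introduced below. Since $\gamma$ is small, it suffices to prove our bounds in this sense.

By $p\sim P$ we mean $P/2<p\le P$. A set of primes is \emph{negligible} if $\E_p$ of its indicator function is $o(1)$. The prime divisors of a nonzero integer of size $N^{O(1)}$ form a negligible set, since they satisfy $\sum(\log p)/p\ll\log\log N$. For a periodic function $\phi$ we write $\bar\phi$ for its mean and $\|\phi\|^2$ for the mean of $|\phi|^2$.

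Every lattice $\Gamma\subset\mathbb{R}^d$ of rank $m$ has a \emph{reduced} basis $v_1,\dots,v_m$, that is, one with $|\sum t_iv_i|\asymp\sum|t_i||v_i|$ and $\prod|v_i|\asymp\det\Gamma$. If $\Gamma$ contains $m$ independent vectors of length $O(M)$, it follows that it has $\asymp M^m/\det\Gamma$ points of length at most $M$, and that their coordinates lie in a box with sides $\asymp M/|v_i|$. For a rational subspace $W$, we write $\det W$ and $[W]_p$ for the determinant and the reduction of $W\cap\Z^d$. Recall that $\det W=\det W^\perp$.

A cube of side $M$ in $\Z^d$ has a standard majorant $\omega\ge0$, at least $1$ on the cube, such that
\begin{equation}\label{major}
\sum_x\omega(x)\ll M^d,\qquad\sum_x\omega(x)e(\xi\cdot x)=0\quad\text{if }\operatorname{dist}(\xi,\Z^d)\ge1/M.
\end{equation}

\subsection{Low subspaces}

\begin{defi}
Let $n\ge2$ be an integer, let $2\le M\le N$ and put $Y=M^{1/(n+1)}$. A rational subspace $W$ is \emph{$(n,M)$-low} if $1\le\dim W<n$ and $\det W\le Y^{n-\dim W}$.
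\end{defi}

\begin{prop}\label{key}
Let $\mathcal K\subset\Z^d$ be a box with all sides at least $M$, and let $X\subseteq\mathcal K$ satisfy $\E_p|[X]_p|/p^d\le1-\eta$. Then there are $P\in[N^c,R]$ and at most $P$ functions $u_j=\sum_{p\sim P}\phi_{j,p}$ with the following properties.
\begin{enumerate}[(i)]
\item For each $j$ there is an $(n,M)$-low subspace $W_j$ with $\|u_j\|^2>P^{\dim W_j/n}$, such that every $\phi_{j,p}$ is a real function on $\F_p^d$ with Fourier support in $[W_j]_p\setminus\{0\}$. If $n=2$, then $|\phi_{j,p}|\le1$.
\item All but $\lesssim|\mathcal K|M^{-n/(n+1)}$ points $x\in X$ satisfy
$$\sum_j|u_j(x)|>c\sum_j\|u_j\|^2.$$
\end{enumerate}
\end{prop}

\noindent\emph{Remark.} The function $u_j$ depends on fewer than $n$ linear forms and has typical size $\|u_j\|$, which is much smaller than $\|u_j\|^2$. So either $X$ obeys a large sieve bound of level $M^{n/(n+1)}$, or its points take unusual values under one of a few projections.

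\subsection{A review of one-dimensional sieves}
The following lemmas are consequences of the large sieve and of Gallagher's larger sieve \cite{Gal}.

\begin{lema}\label{large}
Let $N^c\le P\le N$, let $\phi_p:\F_p\to[-1,1]$ have mean zero for $p\sim P$, and put $A=\sum_p\|\phi_p\|^2$. Let $H\gg P^{1/2}$ and let $t\ge0$ be a bounded integer. Then an interval of length $K$ contains $\ll(K+P^{2t})(A/H^2)^t$ integers $a$ with $|\sum_p\phi_p(a)|\ge H$.
\end{lema}

\begin{proof}
Let $e_t(a)$ be the $t$th elementary symmetric function of the $\phi_p(a)$. There are $o(H^2)$ primes $p\sim P$, so $\sum_p\phi_p(a)^j=o(H^j)$ for $j\ge2$. By Newton's identities, $|e_t(a)|\gg H^t$ for the integers being counted. On the other hand, $e_t$ is a trigonometric polynomial whose frequencies have denominators at most $P^t$, and $\|e_t\|^2\le A^t$. The dual large sieve inequality \cite{Mon} gives $\sum_a|e_t(a)|^2\ll(K+P^{2t})A^t$.
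\end{proof}

\begin{lema}\label{bias}
Fix $\beta>0$ and $m\le d$, and let $\phi_p:\F_p^m\to[0,1]$.
\begin{enumerate}[(i)]
\item In a box with all sides at least $K$, where $1\le K\le N^2$, the proportion of points with $\E_p(\phi_p(x)-\bar\phi_p)\ge\beta$ is $\lesssim K^{-1/2}$.
\item If $R\le D\le N^{2/3}R$, the proportion of $x\in[N]^m$ with $\E_{p\le D}(\phi_p(x)-\bar\phi_p)\ge\beta$ is $\lesssim N^{-1/3}$.
\item If instead $\phi_p:\mathbb P^1(\F_p)\to[0,1]$ and $1\le T\le N$, then $\lesssim T$ primitive vectors $v\in\Z^2$ with $|v|\le T$ satisfy $\E_p(\phi_p(v)-\bar\phi_p)\ge\beta$.
\end{enumerate}
\end{lema}

\begin{proof}
Averaging over one coordinate at a time, we write $\phi_p-\bar\phi_p$ as a sum of $m$ functions bounded by $1$, the $i$th having mean zero in $x_i$. So for (i) and (ii) it is enough to treat functions $\psi_p$ of one variable with mean zero. Discard the primes below $N^c$ and split the others dyadically. For each point being counted, one of the $O(\log N)$ values of $P$ satisfies
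$$\sum_{p\sim P}\frac{P\log p}{2p\log P}\,\psi_p(x)\gg\frac{P}{\log N}.$$
By Lemma \ref{large}, the proportion of such points is $\lesssim P^{-t}+P^t/K$. For (i) choose $t$ with $P^t\le K^{1/2}<P^{t+1}$, and recall that $P\le R$. For (ii) take $K=N$ and the least $t$ with $P^t\ge N^{1/3}$, so that $P^t\le N^{2/3}R$.

For (iii), let $\psi_p$ vanish at $0$ and $\infty$, and on $\F_p^\times$ let it be $\phi_p$ minus its mean there. When $v_1v_2\ne0$, replacing $\phi_p-\bar\phi_p$ by $\psi_p$ changes the average by $o(1)$. A product of the $\psi_p$ over distinct primes is a combination of primitive Dirichlet characters. We may therefore repeat the proof of (i) with $K=T^2$, replacing the large sieve by the dual form of Young's inequality \cite[Corollary 1.4]{Young}: for every $\epsilon>0$,
$$\sum_{\substack{0<|a|,|b|\le T\\(a,b)=1}}\Big|\sum_{q\le Q}\ \sum_{\chi\bmod q\text{ primitive}}c_\chi\,\chi(a)\bar\chi(b)\Big|^2\ll_\epsilon(Q^2+T^2)^{1+\epsilon}\sum_\chi|c_\chi|^2.\qedhere$$
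\end{proof}

\begin{lema}\label{larger}
For $\beta>0$ and $m\le d$ there is $\tau=\tau(m,\beta,\gamma)>0$ such that the following holds. If $\phi_p:\F_p^m\to[0,1]$ satisfy $\E_p\bar\phi_p\le\tau$, and $1\le K\le N^3$, then $O(RK^{m-1})$ integer points $x\in[-K,K]^m$ have $\E_p\phi_p(x)\ge\beta$.
\end{lema}

\begin{proof}
For $m=0$ take $\tau<\beta$. Let $m=1$ and suppose there are at least $R$ such points. If $\mu_p(a)$ is the proportion of them in the class $a$, then counting the prime divisors of their differences gives $\E_p\,p\sum_a\mu_p(a)^2\ll\log N/\log R\ll1$. By Cauchy--Schwarz, $\beta\le\E_p\sum_a\mu_p(a)\phi_p(a)\ll\tau^{1/2}$, which is false for small $\tau$.

For $m>1$, apply induction to the averages of the $\phi_p$ over the last coordinate. For all but $O(RK^{m-2})$ choices of the other coordinates, the case $m=1$ applies.
\end{proof}

\section{A conditional proof of Theorem \ref{hyper}}\label{sechyper}

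We may assume that $\eta\le\min(10^{-5},(1-\alpha)/2)$. In this section ``saturated'' means $\eta$-saturated.

\subsection{The exponent $1/3$}

\begin{lema}\label{third}
Let $d\ge2$ and let $S\subseteq[N]^d$ satisfy $\rho(\Z^d)\le1-\eta$. There are at most $R$ primitive forms $\ell$, with $|\ell|\le N^{1/3}$, such that all but $\lesssim N^{d-2/3}$ points of $S$ lie on saturated hyperplanes $\{\ell=a\}$.
\end{lema}

\begin{proof}
Apply Proposition \ref{key} with $n=2$ and $M=N$. All but $\lesssim N^{d-2/3}$ points of $S$ satisfy $|u_j(x)|>c\|u_j\|^2$ for some $j$. Fix $j$. The line $W_j$ is spanned by a primitive form $\ell$ of length $T\le N^{1/3}$, and $u_j$ is a function of $\ell(x)$, which ranges over an interval of length $K\asymp NT$. We use Lemma \ref{large} with $A=\|u_j\|^2>P^{1/2}$, $H=cA$ and the largest $t$ such that $P^{2t}\le K$. It shows that these points lie on $\ll KP^{-t/2}\lesssim(NT)^{3/4}$ hyperplanes $\{\ell=a\}$.

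The lattice $\ker\ell$ has determinant $T$. In a reduced basis, the part of each hyperplane inside $[N]^d$ lies in a box of volume $\ll N^{d-1}/T$ with sides $\gg N/T$. If the hyperplane is not saturated, Lemma \ref{bias}(i), applied to the indicator functions of the $[S]_p$, shows that $S$ has density $\lesssim(N/T)^{-1/2}$ in this box. So the unsaturated hyperplanes contribute
$$\lesssim(NT)^{3/4}\cdot\frac{N^{d-1}}{T}\cdot\Big(\frac TN\Big)^{1/2}=N^{d-3/4}T^{1/4}\le N^{d-2/3}$$
points.
\end{proof}

It remains to reduce the number of forms. For a primitive form $\ell$ with $|\ell|\le N$, let $\sigma_p(\ell)$ be the variance of $\rho_p(\{\ell=a\})$ over $a\in\F_p$. We make two observations.

\begin{enumerate}[(A)]
\item \emph{For fixed $\tau>0$, only $O(1)$ forms have $\E_p\sigma_p(\ell)>\tau$.} Indeed, Parseval's identity gives $\sum_i\sigma_p(\ell_i)\le1$ whenever the $\ell_i$ are pairwise non-proportional modulo $p$. For a bounded number of pairwise non-proportional forms, this holds outside a negligible set of primes.
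\item \emph{If $\rho(\Z^d)\le1-2\eta$, $\tau$ is small enough and $\E_p\sigma_p(\ell)\le\tau$, then $O(R)$ saturated hyperplanes $\{\ell=a\}$ meet $[N]^d$.} This is Lemma \ref{larger} with $\beta=\eta^2$ and $\phi_p(a)=(\rho_p(\{\ell=a\})-\rho_p(\Z^d))^2$.
\end{enumerate}

The forms of Lemma \ref{third} to which (B) applies account for $O(R^2N^{d-1})$ points, and by (A) there are $O(1)$ others. This proves Theorem \ref{hyper} with $1/3$ in place of $\theta(\alpha)$, for every $\alpha<1$.

\subsection{Plane sections}
For the rest of this section we may assume $1/4\le\alpha\le4/9$. Put $\theta=2\sqrt\alpha-1$ and $D=\lfloor N^{\sqrt\alpha}R\rfloor$. The next lemma is a sieve version of Salberger's global determinant method \cite{Sal}.

\begin{lema}\label{det}
If $X\subseteq[N]^2$ satisfies $\E_{p\le D}|[X]_p|/p^2\le(1+\gamma)\alpha$, then all but $\lesssim N^{1+\theta}$ points of $X$ lie on a union of at most $D$ lines.
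\end{lema}

\begin{proof}
We claim that $X$ lies on a curve of degree at most $D$. If not, there are $s=\binom{D+2}2$ points of $X$ at which the monomials of degree at most $D$ have a nonzero determinant $\Delta$. The degrees of these monomials add up to $\frac23sD$, so
$$\log|\Delta|\le\tfrac23sD\log N+s\log s.$$
Write $|[X]_p|=\alpha_pp^2$. By Taylor expansion about one point in each class, the rows lie modulo $p^j$ in a module with $\alpha_pp^2\binom{j+1}2$ generators. Hence at least $s-\alpha_pp^2\binom{j+1}2$ elementary divisors are divisible by $p^j$. For $p\le D$, summing over $1\le j\le D/(\sqrt\alpha\,p)$ gives
$$v_p(\Delta)\ge\frac{sD}{\sqrt\alpha\,p}\Big(1-\frac{\alpha_p}{3\alpha}\Big)-O(s).$$
Therefore
$$\log|\Delta|\ge\frac{2-\gamma}{3\sqrt\alpha}\,sD\log D-O(sD)\ge\frac{(2-\gamma)(1+\gamma)}3\,sD\log N-O(sD),$$
which contradicts the upper bound and proves the claim.

By a theorem of Binyamini, Cluckers and Novikov \cite{BCN}, an irreducible plane curve over $\mathbb Q$ of degree $e$ has $\ll e^2N^{1/e}(\log N)^{O(1)}$ points in $[N]^2$, with absolute constants. Treating $2\le e\le\log N$ and $e>\log N$ separately, we see that the nonlinear components of our curve contain $\lesssim DN^{1/2}+D^2\lesssim N^{1+\theta}$ points.
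\end{proof}

\begin{lema}\label{lines}
Let $\Pi$ be a coordinate plane. There are $O(1)$ primitive vectors $v\in\Pi$ with $|v|\le N^{1/2}$, and for each of them a family of $\lesssim N^{d-3/2}|v|^{1/2}$ lines of direction $v$, such that these lines cover all but $\lesssim N^{d-1+\theta}$ points of $S$.
\end{lema}

\begin{proof}
We may take $\Pi=\Z^2\times\{0\}$. Write $\Pi_z=\Z^2\times\{z\}$ for $z\in[N]^{d-2}$. By Lemma \ref{bias}(i), $\lesssim N^{d-5/2}$ values of $z$ have $\rho(\Pi_z)>0.45$. We cover these sections by $\lesssim N^{d-3/2}$ lines parallel to the first axis, and consider only the other values of $z$ from now on. For these, Lemma \ref{bias}(i) also gives
\begin{equation}\label{few}
\#\{\text{saturated lines of direction $v$ in $\Pi_z$ meeting }[N]^d\}\lesssim(N|v|)^{1/2}.
\end{equation}

\smallskip\noindent\emph{Step 1: covering by saturated lines.}
Call $z$ \emph{regular} if $\E_{p\le D}\,\rho_p(\Pi_z)\le(1+\gamma)\alpha$. To a regular section we apply Lemma \ref{det}. A line which has $|v|>N^{1/2}$, or which is not saturated, contains $\lesssim N^{1/2}$ points of $S$ (in the second case by Lemma \ref{bias}(i)). So, apart from $\lesssim N^{1+\theta}$ points, the section is covered by at most $D$ saturated lines with $|v|\le N^{1/2}$.

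By Lemma \ref{bias}(ii), there are $\lesssim N^{d-7/3}$ irregular sections. By Lemma \ref{third}, each of them is covered by saturated lines with $|v|\le N^{1/3}$, apart from $\lesssim N^{4/3}$ points.

Altogether we have left out $\lesssim N^{d-1+\theta}$ points. In view of \eqref{few}, it remains to show that the chosen lines outside some $O(1)$ directions cover $\lesssim N^{d-1+\theta}$ points.

\smallskip\noindent\emph{Step 2: the directions in one section.}
We claim that the saturated lines of $\Pi_z$ have $\lesssim T$ directions with $|v|\le T$. The primes with $\rho_p(\Pi_z)\le0.47$ have relative weight at least $0.04$. For such a prime, let $\Theta_p$ be the set of directions of those lines in $[\Pi_z]_p$ that contain at least $0.99p$ points of $[S]_p$. Choose one such line for each of the $k=|\Theta_p|$ directions. Any two meet in one point, so Cauchy--Schwarz gives
$$(0.99kp)^2\le0.47p^2(kp+k^2),$$
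and thus $k\le0.93p$. Let $\phi_p$ be the indicator function of $\Theta_p$ for these primes, and zero for the others. A saturated line has $\rho_p<0.99$ only for primes of relative weight at most $100\eta$. Its direction $v$ therefore satisfies $\E_p(\phi_p(v)-\bar\phi_p)\ge0.04\cdot0.07-100\eta>10^{-3}$, and the claim follows from Lemma \ref{bias}(iii).

\smallskip\noindent\emph{Step 3: comparing the sections.}
Let $\sigma_p(z,v)$ be the variance of $\rho_p$ over the $p$ lines of direction $v$ in $[\Pi_z]_p$. Call the pair $(z,v)$ \emph{heavy} if $\E_p\sigma_p(z,v)>\tau$, where $\tau$ is a small constant. The argument for (B) shows that a pair which is not heavy has $O(R)$ saturated lines. By Step 2, such pairs with $T/2<|v|\le T$ cover $\lesssim N^{d-2}\cdot T\cdot N/T=N^{d-1}$ points.

Let $\bar\sigma_p(v)$ be the mean of $\sigma_p(z,v)$ over $z\in\F_p^{d-2}$. These means again add up to at most $1$ over distinct directions modulo $p$. So, as in (A), only $O(1)$ vectors $v$ have $\E_p\bar\sigma_p(v)>\tau'$, for any fixed $\tau'>0$. These are the directions that we keep.

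If $\tau'$ is small enough, Lemma \ref{larger} shows that any other $v$ belongs to $\lesssim N^{d-3}$ heavy pairs. This leaves $\lesssim T^2N^{d-3}$ heavy pairs with $T/2<|v|\le T$. Those with $z$ regular have $T\ll N^{1/2}$ and cover
$$\lesssim T^2N^{d-3}\cdot D\cdot N/T\ll N^{d-3/2}D\lesssim N^{d-1+\theta}$$
points. Those with $z$ irregular have $T\ll N^{1/3}$, and by \eqref{few} they cover
$$\lesssim T^2N^{d-3}\cdot(NT)^{1/2}\cdot N/T=T^{3/2}N^{d-3/2}\ll N^{d-1}$$
points. Summing over dyadic $T$ completes the proof.
\end{proof}

\subsection{From lines to hyperplanes}
We prove the following statement by induction on $0\le m\le d-1$. There are $O(1)$ flats $U$ through the origin, of dimension $m$, such that all but $\lesssim N^{d-1+\theta}$ points $x\in S$ satisfy $\rho(x+U)\ge1-m\eta/d$ for one of them. The case $m=0$ is trivial, and the case $m=d-1$ is Theorem \ref{hyper}.

Let $U$ be one of the flats of dimension $m\le d-2$. Choose a coordinate plane meeting $U$ only at the origin, and apply Lemma \ref{lines} to it. For each resulting vector $v$, let $U'$ be the flat spanned by $U$ and $v$. Suppose that a line $x_0+\Z v$ of the corresponding family has $\rho(x_0+U')<1-(m+1)\eta/d$.

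The function $t\mapsto\rho_p(x_0+tv+U)$ has mean $\rho_p(x_0+U')$, unless $p$ lies in the negligible set of primes dividing $[U':U+\Z v]$. By Lemma \ref{bias}(i), only $\lesssim(N/|v|)^{1/2}$ points $x\in[N]^d$ on this line have $\rho(x+U)\ge1-m\eta/d$. The family has $\lesssim N^{d-3/2}|v|^{1/2}$ lines, so there are $\lesssim N^{d-1}$ such points in all. Hence the flats $U'$ satisfy the statement for $m+1$. \qed

\section{A conditional proof of Theorem \ref{flats}}\label{secflats}

\begin{prop}\label{incr}
Let $d\ge1$ and $\eta>0$, let $n\ge1$ be a power of two and let $X\subseteq[M]^d$ with $1\le M\le N$. Suppose that $X$ does not $\eta$-saturate any flat of codimension at most $84n$ which meets $X$ and whose direction is spanned by integer vectors of length at most $M$. Then $|X|\lesssim M^{d-1+1/n}$.
\end{prop}

To deduce Theorem \ref{flats}, choose $n$ with $1/\varepsilon<n\le2/\varepsilon$ and let $X$ be the set of points of $S$ that lie on no saturated flat of codimension at most $84n$. A flat saturated by $X$ is saturated by $S$, so the proposition applies with $M=N$.

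\begin{proof}
We use a density increment argument, together with induction on $n$. The case $n=1$ is trivial. Let $n\ge2$ and suppose that $|X|\ge R^CM^{d-1+1/n}$, with $C$ large in terms of $d$ and $n$. Then $M\gg R^C$. Also $d>84n$, since each point of $X$ is a saturated flat. Put
$$Z=M^{1/2n},\qquad M'=\lfloor M/(dZ)\rfloor,\qquad\kappa=1/(13n),$$
and let $B$ be the ball of radius $dM$ about the origin. For a subgroup $\Gamma\subseteq\Z^d$ define
$$\delta(\Gamma)=\max_x\frac{|X\cap(x+\Gamma)|}{|\Gamma\cap B|},\qquad h(\Gamma)=Z^{d-\operatorname{rank}\Gamma}\det\Gamma\ge1.$$
Call $\Gamma$ \emph{admissible} if $h(\Gamma)\le Z^{42n}$.

Suppose that $\Gamma'\subseteq\Gamma$ and $x_0\in X$. Each coset of $\Gamma'$ meeting $X\cap(x_0+\Gamma)$ has at least $|\Gamma'\cap B|$ points in $x_0+(\Gamma\cap2B)$. So every $\Gamma'$-invariant function $g\ge0$ satisfies
\begin{equation}\label{transfer}
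\sum_{x\in X\cap(x_0+\Gamma)}g(x)\le\delta(\Gamma')\sum_{x\in x_0+(\Gamma\cap2B)}g(x).
\end{equation}
In particular $\delta(\Gamma)\ll\delta(\Gamma')$. Let $\Gamma^\circ$ be generated by the vectors of length at most $Z$ in a reduced basis of $\Gamma$. Then $\delta(\Gamma^\circ)\gg\delta(\Gamma)$ and $h(\Gamma^\circ)\ll h(\Gamma)$.

\smallskip\noindent\emph{Step 1: an extremal lattice.}
If $\Gamma$ is admissible, then $\Gamma^\circ$ has rank $m\ge d-42n$. For $x_0\in X$, we use its basis $v_1,\dots,v_m$ to identify $x_0+\Gamma^\circ$ with $\Z^m$. The points of $x_0+(\Gamma^\circ\cap2B)$ then lie in a box $\mathcal K$ with sides at least $M'$ and $|\mathcal K|\asymp|\Gamma^\circ\cap B|$. Let $X'\subseteq\mathcal K$ correspond to $X\cap(x_0+\Gamma^\circ)$.

Vectors of length at most $M'$ in $\Z^m$ have length at most $M$ in $\Z^d$, and the $v_i$ stay independent modulo $p$ outside a negligible set of primes. Hence $X'$ does not $(\eta/2)$-saturate any flat of codimension at most $42n$ in $\Z^m$ which meets $X'$ and has direction spanned by such vectors. Cutting $\mathcal K$ into cubes of side $M'$ and applying the case $n/2$, we get
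$$\delta(\Gamma)\lesssim(M')^{-1+2/n}\ll Z^3M^{-1+1/n}.$$
As $C$ is large, $\delta(\Gamma)\le Z^3\delta(\Z^d)$ for every admissible $\Gamma$.

Choose an admissible $\Gamma_0$ maximizing $\delta h^{-\kappa}$. Comparison with $\Z^d$ gives $h(\Gamma_0)\le Z^{3/\kappa}=Z^{39n}$. From now on $\Gamma=\Gamma_0^\circ$. Then $h(\Gamma)\ll Z^{39n}$, $\delta(\Gamma)\gg\delta(\Z^d)$, and
\begin{equation}\label{extremal}
\delta(\Gamma')\ll\delta(\Gamma)\big(h(\Gamma')/h(\Gamma)\big)^\kappa\quad\text{for every admissible }\Gamma'.
\end{equation}
Take $X'\subseteq\mathcal K$ as above, for a coset attaining $\delta(\Gamma)$.

\smallskip\noindent\emph{Step 2: applying the sieve.}
Since $X'$ does not $(\eta/2)$-saturate $\Z^m$, we may apply Proposition \ref{key} with parameters $(2n,M')$. Its exceptional set has size $\lesssim|\mathcal K|(M')^{-2n/(2n+1)}\ll|\mathcal K|M^{-1+1/n}$, and so is smaller than $|X'|/2$. Averaging over $X'$, we find one function $u=\sum_{p\sim P}\phi_p$, attached to a $(2n,M')$-low subspace $W$ of dimension $w$, such that
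\begin{equation}\label{lower}
\E_{x\in X'}|u(x)|\gg\|u\|^2>P^{w/2n}.
\end{equation}

Let $U\subseteq\Gamma$ correspond to $W^\perp\cap\Z^m$. Its Pl\"ucker coordinates in the basis $v_i$ are at most $\det W\le Z^{2n-w}$ in absolute value, and any wedge product of the $v_i$ has length $\ll\det\Gamma$. Hence $h(U)\ll Z^{2n}h(\Gamma)=Mh(\Gamma)$. The function $\phi_p$ is invariant under $\Gamma_p=U+p\Gamma$, which satisfies $h(\Gamma_p)=p^wh(\Gamma)$. Thus $U$ and the $\Gamma_p$ are admissible.

Since $\Gamma_p$ contains the vectors $pv_i$, of length at most $M$, we have $|\Gamma_p\cap B|\asymp p^{-w}|\Gamma\cap B|$. By \eqref{extremal}, every $\Gamma_p$-invariant function $g\ge0$ therefore satisfies
\begin{equation}\label{oneprime}
\E_{x\in X'}g(x)\ll P^{w\kappa}\bar g.
\end{equation}

\smallskip\noindent\emph{Step 3: an upper bound for $u$.}
Write $\phi_p=\phi_p'+\phi_p''$, where $\phi_p''$ is $\phi_p\mathbf 1_{|\phi_p|>\|u\|}$ minus its mean. By \eqref{oneprime},
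$$\E_{x\in X'}\sum_p|\phi_p''(x)|\ll P^{w\kappa}\sum_p\frac{\|\phi_p\|^2}{\|u\|}=P^{w\kappa}\|u\|.$$

Now put $u'=\sum_p\phi_p'$ and let $t$ be the largest integer with $P^{2t}\le M'$. Then $t=O(1)$ and $M\le P^{6t}$. Over a full period the $\phi_p'$ are independent, have mean zero, are bounded by $2\|u\|$ and have total variance at most $\|u\|^2$. So the mean of $(u')^{2t}$ is $O(\|u\|^{2t})$. The frequencies of $(u')^{2t}$ have denominators at most $M'$, so by \eqref{major} the same bound holds for its average over $\mathcal K$. As $u'$ is $U$-invariant, \eqref{transfer} and \eqref{extremal} give
$$\E_{x\in X'}u'(x)^{2t}\ll\frac{\delta(U)}{\delta(\Gamma)}\|u\|^{2t}\ll M^\kappa\|u\|^{2t}\le\big(P^{3\kappa}\|u\|\big)^{2t}.$$

Altogether $\E_{x\in X'}|u(x)|\ll P^{3w\kappa}\|u\|$. With \eqref{lower} this yields $P^{w/2n}<\|u\|^2\ll P^{6w/13n}$, which is false for large $N$.
\end{proof}

\section{The proof of Proposition \ref{key}}\label{seckey}

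Consider trigonometric polynomials of the form
$$F(x)=\sum_{p\sim P}\ \sum_{b\in\F_p^d\setminus\{0\}}a(p,b)\,e(b\cdot x/p),$$
so that $\|F\|^2=\sum|a(p,b)|^2$. We write $F|_W$ for the part of the sum with $b\in[W]_p$. Recall that $Y=M^{1/(n+1)}$. In this section ``low'' means $(n,M)$-low.

\begin{lema}\label{moment}
Let $N^c\le P\le R$ and $P^r\le Y^n$. Let $F_1,\dots,F_r$ be as above and involve disjoint sets of primes. Suppose that $\|F_i\|^2\le P$, and that $\|F_i|_W\|^2\le P^{\dim W/n}$ for every low $W$. Then the average of $|F_1\cdots F_r|^2$ over any cube of side $M$ is $\lesssim P^r$.
\end{lema}

\begin{proof}
Let $a_i$ denote the coefficients of $F_i$. Then $\nu_i=|a_i|^2/P$ is a measure of mass at most $1$ on the pairs $(p,b)$. The frequencies $\xi=\sum_ib_i/p_i$ of the product are distinct modulo $\Z^d$. Let $\mathcal N(\xi)$ be the number of them within distance $1/M$ of $\xi$. By \eqref{major} and the inequality $2|aa'|\le|a|^2+|a'|^2$, the average in question is
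$$\ll P^r\int\mathcal N(\xi)\,d\nu_1\cdots d\nu_r.$$

For $0\le t\le r$ let $\Lambda_t=\Z^d+\sum_{i\le t}\Z\,b_i/p_i$. For a rational subspace $W$ of dimension $w$, put
$$\psi_t(W)=\frac{P^{w^2-tw/n}}{\det(\Lambda_t\cap W)},\qquad\Phi_t=\max_W\psi_t(W),$$
with $\psi_t(0)=1$. This is a height function of the type used in \cite{EM,EMM}.

We first show that $\mathcal N(\xi)\ll\Phi_r$. Let $q=p_1\cdots p_r$, and let $\xi'$ be a frequency of denominator $q'$, represented so that $|\xi-\xi'|\le1/M$. The vector $y=q'(\xi-\xi')$ lies in $\Lambda_r$ and has length at most $P^r/M\le1/Y$. Since $y\equiv q'\xi$ modulo $\Z^d$, it determines $q'$ modulo $q$. As $q'\le2^rq$, each $y$ comes from $O(1)$ frequencies $\xi'$. If $W$ is the span of the vectors of $\Lambda_r$ of length at most $1/Y$, we conclude that
$$\mathcal N(\xi)\ll\frac{Y^{-w}}{\det(\Lambda_r\cap W)}\le\psi_r(W)\le\Phi_r.$$

It remains to bound the integral of $\Phi_r$. Every lattice $\Lambda$ commensurable with $\Z^d$ satisfies
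$$\det(\Lambda\cap W)\det(\Lambda\cap W')\ge\det(\Lambda\cap W\cap W')\det(\Lambda\cap(W+W'))$$
(see \cite[Lemma 5.6]{EMM}). If neither of $W,W'$ contains the other, passing to $W\cap W'$ and $W+W'$ preserves the sum of the dimensions and raises the sum of their squares by at least $2$. In that case $\psi_t(W)\psi_t(W')\le P^{-2}\Phi_t^2$. So the subspaces with $\psi_t(W)>\Phi_t/P$ form a chain $\mathcal C_t$, which depends only on the first $t$ pairs $(p_i,b_i)$.

Since the primes are distinct,
$$\det(\Lambda_t\cap W)=\det W\prod_{i\le t,\ b_i\in[W]_{p_i}}p_i^{-1}.$$
Thus $\psi_{t+1}(W)/\psi_t(W)$ equals $p_{t+1}P^{-w/n}$ if $b_{t+1}\in[W]_{p_{t+1}}$, and $P^{-w/n}$ otherwise. This shows that $\psi_{t+1}(W)\le\Phi_t$ unless $W\in\mathcal C_t$, $1\le w<n$ and $b_{t+1}\in[W]_{p_{t+1}}$. Moreover, if $1\le w<n$ and $W$ is not low, then
$$\psi_{t+1}(W)\le\frac{P^{w^2}P^{r(1-w/n)}}{\det W}\le\frac{P^{d^2}Y^{n-w}}{\det W}\le P^{d^2}.$$
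Therefore
$$\Phi_{t+1}\le P^{d^2}+\Phi_t+\Phi_t\sum_{W\in\mathcal C_t\text{ low}}P^{1-w/n}\,\mathbf 1_{b_{t+1}\in[W]_{p_{t+1}}}.$$
The sum has at most $d$ terms, and by hypothesis each has $\nu_{t+1}$-integral at most $1$. So $\int\Phi_{t+1}\,d\nu_{t+1}\le P^{d^2}+(d+1)\Phi_t$. Since $\Phi_0\le P^{d^2}$ and $r=O(1)$, the integral of $\Phi_r$ is $O(P^{d^2})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
The primes with $|[X]_p|\le(1-\eta/2)p^d$ have relative weight at least $\eta/2$. So for some $P\in[N^c,R]$ there is a set $\mathcal P$ of $\gg P/\log P$ such primes with $p\sim P$. Let $r$ be the largest integer with $P^r\le Y^n$. If $r=0$ then $Y^n\le R$ and there is nothing to prove. Otherwise, split $\mathcal P$ into $r$ parts $\mathcal P_i$ of comparable size and put
$$G_i=\sum_{p\in\mathcal P_i}\big(\mathbf 1_{[X]_p}-|[X]_p|/p^d\big).$$
Then $\|G_i\|^2\le|\mathcal P_i|$, and $G_i\ge\eta|\mathcal P_i|/2$ on $X$.

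Start with $F_i=G_i$. As long as some low $W$ has $\|F_i|_W\|^2>P^{\dim W/n}$, subtract $F_i|_W$ from $F_i$ and add it to the list of the $u_j$. The $u_j$ have disjoint Fourier supports, so $\sum_j\|u_j\|^2\le|\mathcal P|$, and the process stops after at most $P$ steps in total.

At each prime, the Fourier support that we remove is invariant under $b\mapsto-b$, so the $\phi_{j,p}$ are real. If $n=2$, every $[W]_p$ is a line, and its nonzero frequencies are removed all at once. Each $\phi_{j,p}$ is then either zero, or the average of $\mathbf 1_{[X]_p}$ along a family of parallel hyperplanes minus its mean. This proves (i).

The final $F_i$ satisfy the hypotheses of Lemma \ref{moment}. Covering $\mathcal K$ by cubes of side $M$, we see that the number of $x\in\mathcal K$ with $F_i(x)\ge\eta|\mathcal P_i|/4$ for every $i$ is
$$\lesssim|\mathcal K|P^r|\mathcal P|^{-2r}\lesssim|\mathcal K|P^{-r}\lesssim|\mathcal K|Y^{-n}.$$
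For any other $x\in X$, there is some $i$ with
$$\sum_j|u_j(x)|\ge G_i(x)-F_i(x)>\eta|\mathcal P_i|/4\gg|\mathcal P|\ge\sum_j\|u_j\|^2.$$
This proves (ii).
\end{proof}

\section{Ill-distributed sets with no further structure}\label{examples}

In these examples $d\ge2$ and $\eta<1/2$. The first shows that the conclusion of Theorem \ref{walsh} fails at $k=d$.

\begin{ej}
Let $2^{-d}\le\alpha<1$. A suitable iterate $f$ of a monic quadratic polynomial takes at most $\alpha p$ values modulo every large prime $p$ (see \cite{Shao}). Let $q$ be the product of the remaining primes. The points $x\in[N]^d$ with $x_1\in f(q\Z)$ and $q\mid x_2,\dots,x_d$ occupy at most $\alpha p^d$ classes for every $p$. There are $\gg N^{d-1+1/\deg f}$ of them, while a nonzero polynomial of bounded degree has only $O(N^{d-1})$ zeros in $[N]^d$.
\end{ej}

The next two show that the exponent $d-1$ in our theorems is optimal.

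\begin{ej}
Fix $m$, let $q=\prod_{p\le4m}p$, and let $S$ consist of the points of $q\Z^d\cap[N]^d$ on the hyperplanes $x_1=ix_2$, $1\le i\le m$. Then $|[S]_p|\le p^d/4$ for every $p$. Any other hyperplane flat meeting $[N]^d$ has $\rho_p\le m/p$ outside a negligible set of primes, and so is not saturated. If $m>C$, the saturated hyperplanes in any $C$ directions therefore miss $\gg N^{d-1}$ points of $S$.
\end{ej}

\begin{ej}
For each $x\in[N]^d$ there are $\gg N$ integers $1\le m\le N^2$ for which $|x|^2+m$ is a square. So for some such $m$ the set
$$S=\{x\in6\Z^d\cap[N]^d:|x|^2+m\text{ is a square}\}$$
has $\gg N^{d-1}$ points. Counting along lines parallel to an axis gives $|[S]_p|\le(\frac12+\frac3{2p})p^d$ for $p\ge5$. Thus $|[S]_p|\le\frac45p^d$ for every $p$.

Let $L$ be a flat of positive dimension through a point $x\in S$, and let $v\ne0$ be an integer vector of length at most $N$ parallel to it. The discriminant $\Delta(y)$ of the quadratic $t\mapsto|y+tv|^2+m$ has degree at most two in $y$, and $\Delta(x)<0$. If $p\nmid2|v|^2\Delta(x)$, then $\Delta$ vanishes on a proportion at most $2/p$ of $[L]_p$, and so $\rho_p(L)\le\frac12+O(1/p)$. Hence no point of $S$ lies on a saturated flat of positive dimension.
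\end{ej}

\section{Further results and conjectures}\label{further}

\subsection{An improved large sieve}
Lemma \ref{third} and Proposition \ref{incr} use only the primes up to $R$. When there are no saturated flats they are simply upper bounds, and they improve the exponent $d-1/2$ of the large sieve under a purely local condition.

\begin{coro}
Let $d,\varepsilon,\eta,\gamma$ be as in Theorem \ref{hyper}, fix $p_0$, and let $S\subseteq[N]^d$. If $[S]_p$ omits a proportion at least $\eta$ of every affine hyperplane of $\F_p^d$ for $p_0\le p\le N^\gamma$, then $|S|\ll N^{d-2/3+\varepsilon}$. If the same holds for every affine subspace of codimension at most $168/\varepsilon$, then $|S|\ll N^{d-1+\varepsilon}$.
\end{coro}

\begin{proof}
For large $N$, neither $\Z^d$ nor any flat of the codimension in question is $(\eta/2)$-saturated. Apply Lemma \ref{third} and Proposition \ref{incr} respectively.
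\end{proof}

\subsection{The remaining range}

\begin{conj}
Theorem \ref{hyper} holds with $\theta(\alpha)=0$ for every $\alpha<1$.
\end{conj}

For $d=2$ there are about $Q^3$ fractions of denominator at most $Q$, and these cannot be $1/N$-separated once $Q$ is much larger than $N^{2/3}$. So the level in Lemma \ref{third} is the limit of an argument based on spacing. The conjecture applies in particular to the points at which a polynomial in two variables takes square values, and in this way it is related to Serre's question on thin sets in its affine form (see \cite{BPW,BPW2}).

Finally, our results say nothing about the internal structure of the sets $A_i$. That is the inverse sieve problem for $d=1$.

\end{document}
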